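\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\frM}{\mathfrak{M}}
\newcommand{\frN}{\mathfrak{N}}
\newcommand{\frV}{\mathfrak{V}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\pp}{\mathrm{PP}}
\newcommand{\ev}{\mathrm{ev}}
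\newcommand{\tw}{\mathrm{tw}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\argmr}{[\mathbb{A}^r/\GG_m^r]}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{A Logarithmic Mirror Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a mirror theorem for the genus zero logarithmic Gromov--Witten theory of a smooth projective variety relative to a simple normal crossings divisor with nef components. It computes the descendant invariants with ambient insertions, for all contact orders, from a hypergeometric modification of the $J$-function of the variety. The mirror map is piecewise polynomial. With the help of a torus action, the recursion behind the theorem also determines these invariants when the components are not nef.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

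\subsection{Results}

Let $X$ be a smooth complex projective variety and $D=D_1+\dots+D_r$ a simple normal crossings divisor. Write $H$ for the even rational cohomology of $X$, put $d(\beta)=(D_i\cdot\beta)_i$, and let $\sigma=\RR^r_{\geq0}$ have coordinates $x_1,\dots,x_r$. We compute the genus zero logarithmic Gromov--Witten invariants of $(X,D)$.

A marking of a stable logarithmic map has a contact order $u\in\NN^r$, and tropicalisation gives the component carrying it a position in $\sigma$. At each marking we may therefore insert a class $\gamma\in H$, a power $\psi^k$, and a continuous piecewise polynomial function $g$ of the position. The usual descendants have $g=1$. For $w\in\ZZ^r$, let $\pp_w$ be the space of continuous piecewise polynomials on $\sigma$, defined over $\QQ$, which vanish on the facet $x_i=0$ whenever $w_i>0$. Put
\[
\cH=\bigoplus_{w\in\ZZ^r}\pp_w\otimes H[z,z^{-1}]\,y^w,\qquad
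\cH^+=\bigoplus_{w\in\ZZ^r}\pp_w\otimes H[z]\,y^w,
\]
and record the insertion above as $g\gamma(-z)^ky^{-u}\in\cH^+$.

We define correlators $\langle t_0,\dots,t_n\rangle_\beta$ for all $t_j\in\cH^+$. They depend on parameters $\lambda=(\lambda_1,\dots,\lambda_r)$. When the $D_i$ are nef and the contact orders are non-negative, their values at $\lambda=0$ are the logarithmic invariants of \cite{AC,Chen,GS}. We also give explicit formulas, \eqref{projection} and \eqref{pairing}, for a projection $F\mapsto F^+$ of $\cH$ onto $\cH^+$ and a pairing $\Omega$ on $\cH$ with values in $\QQ[\lambda]$.

Let $\sum_\beta Q^\beta J_\beta(t,z)=z+t+O(z^{-1})$ be the big $J$-function of $X$. Let $\frm\cH^+$ denote the series in $Q$ and auxiliary formal variables with coefficients in $\cH^+$ and no constant term. Write $s\in\frm\cH^+$ as $s_0+zc$ with $s_0$ independent of $z$, and set
\begin{equation}\label{Ifunction}
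I(s)=\sum_\beta \sM_\beta\Big(Q^\beta y^{d(\beta)}\,(J_\beta+z\partial_cJ_\beta)(s_0,z)\Big).
\end{equation}
Here functions of $x$ and $y$ are treated as scalars when $J_\beta$ is evaluated, and the operator $\sM_\beta$ multiplies the coefficient of $y^w$ by
\[
\prod_{i=1}^r\prod_{k=1}^{D_i\cdot\beta}\big(x_i+(k-w_i)z\big).
\]

\begin{theorem}\label{mirror}
Suppose that each $D_i$ is nef. Then $I(s)\in z+\frm\cH$, the mirror map $\tau(s)=I(s)^+-z$ is a bijection of $\frm\cH^+$, and for every $G\in\cH^+$
\[
\Omega\big(I(s),G\big)=\sum_{\beta,n}\frac{Q^\beta}{n!}\big\langle G,\underbrace{\tau(s),\dots,\tau(s)}_{n}\big\rangle_\beta.
\]
\end{theorem}

The mirror map is inverted order by order, so each invariant is obtained in finitely many steps. Theorem \ref{mirror} follows from a description of the logarithmic analogue of Givental's cone. Near a generic point $\xi\in\sigma$ an element $F\in\cH$ is polynomial in $x$. Let $F|_\xi$ be the result of substituting $x_i=\lambda_i+D_i+w_iz$ in the coefficient of $y^w$ of this polynomial.

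\begin{theorem}\label{cone}
Suppose that each $D_i$ is nef. An element $F\in z+\frm\cH$ is a value of the logarithmic $J$-function of $(X,D)$ if and only if, for every generic $\xi\in\sigma$, the series $F|_\xi$ lies on Givental's cone for $X$ twisted by the equivariant Euler class of $\bigoplus_i\cO_X(D_i)$.
\end{theorem}

For log Fano pairs we obtain a closed formula.

\begin{theorem}\label{fano}
Suppose that each $D_i$ is nef and that $K_X+D$ is negative on every rational curve. Let $\beta\neq0$ and let $u_0,\dots,u_n\in\NN^r$ sum to $d(\beta)$. The logarithmic invariant with these contact orders, with $\gamma\psi^k$ inserted at marking $0$ and $1$ at the others, is the coefficient of $z^{n-k-1}$ in
\[
\int_X\gamma\,J_\beta(0,z)\prod_{i=1}^r\ \prod_{0\leq m\leq D_i\cdot\beta,\ m\neq u_{0,i}}(D_i+mz).
\]
\end{theorem}

For log Calabi--Yau pairs the correction to this formula is governed by piecewise linear functions which depend only on the regularised quantum period of $X$ and the degrees $d(\beta)$; see Proposition \ref{cy}. Finally, the recursion underlying these results, Theorem \ref{recursion}, needs no positivity. This has the following consequence.

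\begin{theorem}\label{general}
Let $D$ be any simple normal crossings divisor on $X$. The invariants of $(X,D)$ described above are determined by applying Theorem \ref{recursion} to the equivariant absolute theory of an explicit blow-up of $X\times(\PP^1)^r$ and taking a limit. If $X$ is toric and $D$ is any union of toric divisors, one can use $X$ itself.
\end{theorem}

All of these results are in genus zero, and they do not cover insertions from the non-ambient cohomology of the strata of $D$. Correlators with negative contact orders are defined by a formula and play an auxiliary role. We do not compare them with the punctured or pierced invariants of \cite{ACGS,BNR2,HHS}.

\subsection{Why Piecewise Polynomials?}

Battistella and Nabijou \cite{BN} proposed to reach mirror formulas for pairs through quasimaps, and Shafi \cite{Shafi} constructed logarithmic quasimap spaces for simple normal crossings pairs with this application in view. Theorem \ref{mirror} is a formula of the kind sought there. Our proof does not pass through quasimap spaces, so $X$ need not be a GIT quotient.

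\subsection*{The mirror map} A mirror map records the contribution of rational tails. In the logarithmic setting a tail is a leaf of a tropical curve in $\sigma$, and the edge leading to it can grow only until the leaf meets the boundary. If the edge has slope $w$ and is attached at $x$, its greatest length is $\min_{w_i>0}x_i/w_i$. For a smooth divisor this is linear in $x$. With several components it is only piecewise linear, which is why the state space has to be enlarged.

\subsection*{Logarithms and roots} Tseng and You \cite{TY} proved a mirror theorem for the multi-root stacks of a nef pair, and noted that no mirror theorem was known for the logarithmic invariants. The two theories are different \cite{NR}, but Shafi suggested that they should be much closer once rational tails are removed. We confirm this for $I$-functions. The Tseng--You series is a specialisation of \eqref{Ifunction}, and the two theories extract different mirror maps from it.

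\subsection{Outline}

Section \ref{absolute} recalls the twisted cone and proves that it is preserved by a certain substitution. Section \ref{space} constructs the projection and the pairing. In Section \ref{invariants} we express the logarithmic invariants as twisted absolute invariants with a tropical factor, which can be computed one edge at a time. In Section \ref{proof} we sum over trees and prove Theorems \ref{mirror} and \ref{cone}. Section \ref{examples} treats log Fano and log Calabi--Yau pairs, Section \ref{nonnef} proves Theorem \ref{general}, and Section \ref{comparison} makes the comparison with the orbifold theory.

\subsection{History}

Our input from the absolute theory is the quantum Lefschetz theorem of Coates and Givental \cite{CG}. For a smooth divisor, Gathmann \cite{Gat} related tangency conditions to hypergeometric series, and Fan, Tseng and You \cite{FTY} proved a mirror theorem using root stacks.

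For several components there are reconstruction results. Nabijou and Ranganathan \cite{NR} treat maximal contacts by reducing the rank. Battistella, Nabijou and Ranganathan \cite{BNR} identify genus zero logarithmic invariants with orbifold invariants of a blow-up which depends on the numerical data, and whose boundary is usually not nef. Maulik and Ranganathan \cite{MR} show that in every genus the logarithmic invariants are determined by the absolute invariants of the strata. Cobos Rabano, Manolache and Shafi \cite{CMS} prove a local-logarithmic correspondence for quasimaps, and Herr, Holmes and Spelier \cite{HHS} prove logarithmic splitting formulas. To our knowledge no logarithmic mirror theorem for several components has appeared.

Several ideas below are borrowed. Characterising a cone by its restrictions to fixed loci goes back to Givental and, for toric bundles, to Brown \cite{Brown}; our chambers play the part of the fixed loci. Piecewise polynomials vanishing on the boundary are used in \cite{PRSS}, and for negative tangency in \cite{BNR2,HHS}. The description of genus zero logarithmic maps in Section \ref{invariants} is in the spirit of \cite{RW}.

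\section{Absolute invariants with divisors}\label{absolute}

The $D_i$ are not assumed nef unless we say so. Put $L_i=\cO_X(D_i)$, $\delta_i=\lambda_i+D_i$ and $K=\QQ(\lambda)$.

All series are in the Novikov variables $Q^\beta$ and finitely many auxiliary variables. They are filtered by order, with curve classes measured by an ample divisor. For a vector space $V$, we write $\frm V$ for the series of positive order with coefficients in $V$. A map $\Phi\colon\frm V\to\frm V$ is \emph{contracting} if it raises the order to which any two inputs agree. Such a map has a unique fixed point, and $\mathrm{id}+\Phi$ is a bijection. The symbols $[\ ]_{<0}$ and $[\ ]_{\geq0}$ denote truncations in powers of $z$. Unstable terms are omitted from all sums.

The twisted invariants $\langle\cdots\rangle^{\tw}_\beta$ are the genus zero descendant invariants of $X$ with the extra factor
\[
e_\lambda=\prod_{i=1}^r e\big(R\pi_*f^*L_i\otimes\lambda_i\big)
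\]
in the integrand. Let $\phi_\nu,\phi^\nu$ be dual bases of $H\otimes K$ for the pairing $(\gamma,\gamma')=\int_X\gamma\gamma'\delta_1\cdots\delta_r$.

\begin{definition}
Let $A$ be a $K$-algebra. The points of the \emph{twisted cone} $\cL$ over $A$ are the series
\[
J^{\tw}(t)=z+t(z)+\sum_{\beta,n,\nu}\frac{Q^\beta y^{d(\beta)}}{n!}\Big\langle\frac{\phi_\nu}{z-\psi},t(-\psi),\dots,t(-\psi)\Big\rangle^{\tw}_\beta\phi^\nu,
\]
where $t\in\frm\big(H\otimes A[[z]][y^{\pm1}]\big)$ is inserted $n$ times.
\end{definition}

We use two known results. The first is the ruling of the cone \cite[Theorem 1]{Giv}, \cite[Appendix B]{CCIT}. For $\tau$ independent of $z$, define an operator $U_\tau$ by $U_\tau\gamma=\partial_\gamma J^{\tw}(\tau)$, and let $*$ be the twisted quantum product at $\tau$. Then the points of $\cL$ are exactly the series
\begin{equation}\label{ruling}
zU_\tau v,\qquad \tau\in\frm\big(H\otimes A[y^{\pm1}]\big),\quad v\in1+\frm\big(H\otimes A[[z]][y^{\pm1}]\big).
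\end{equation}
With $\nabla_i=D_i+zy_i\partial_{y_i}$, the quantum differential equation and the divisor equation read
\begin{equation}\label{qde}
z\partial_\gamma U_\tau=U_\tau\circ(\gamma*),\qquad \nabla_iU_\tau=U_\tau\circ(D_i*),
\end{equation}
where $\tau$ is held fixed in the second formula.

The second result is the quantum Lefschetz theorem \cite[Theorem 2]{CG}. If the $D_i$ are nef and $t$ is independent of $z$, then
\[
I^{\tw}(t)=\sum_\beta Q^\beta y^{d(\beta)}J_\beta(t,z)\prod_{i=1}^r\prod_{k=1}^{D_i\cdot\beta}(\delta_i+kz)
\]
lies on $\cL$. (It is stated there with all $\lambda_i$ equal. To separate them, apply it on $X\times(\PP^N)^r$ for all $N$, twisting $L_i$ by $\cO(1)$ from the $i$th factor.) By \eqref{ruling} and \eqref{qde} it follows that
\begin{equation}\label{lefschetz}
(I^{\tw}+z\partial_cI^{\tw})(t)\in\cL\qquad\text{for all }c\in\frm\big(H\otimes A[z][y^{\pm1}]\big).
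\end{equation}

The next lemma is a variant of the invariance of the cone under differential operators used in \cite{CG,Giv2}.

\begin{lemma}\label{shift}
Let $W=\sum_wW_w(x,z)y^w$ be a point of $\cL$ over $A=K[[x-\lambda]]$. Then
\[
\widehat W=\sum_wW_w(\delta+wz,z)\,y^w
\]
is a point of $\cL$ over $K$.
\end{lemma}

\begin{proof}
Put $W^\epsilon=\sum_wW_w(x+\epsilon(D+wz),z)y^w$, where $D$ stands for the vector $(D_i)_i$. The $D_i$ are nilpotent, so Taylor expansion defines this as a Laurent series in $z$ over $A[\epsilon]$ at each order. It satisfies
\begin{equation}\label{heat}
\partial_\epsilon W^\epsilon=\sum_i\partial_{x_i}\nabla_iW^\epsilon.
\end{equation}
We solve the same equation on the cone. Let $F=zU_\tau v$, with $\tau$ and $v$ depending on $x$, $y$ and $\epsilon$. By \eqref{qde},
\[
\nabla_iF=zU_\tau v_i,\qquad v_i=(D_i+y_i\partial_{y_i}\tau)*v+zy_i\partial_{y_i}v.
\]
Using \eqref{qde} again, $F$ satisfies \eqref{heat} if and only if
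\[
(\partial_\epsilon\tau)*v+z\partial_\epsilon v=\sum_i\big((\partial_{x_i}\tau)*v_i+z\partial_{x_i}v_i\big).
\]
The right-hand side is a power series in $z$ of positive order, and $v|_{z=0}$ is invertible for $*$. Setting $z=0$ therefore expresses $\partial_\epsilon\tau$ in terms of $\tau$, $v$ and their derivatives in $x$ and $y$, and the remaining terms do the same for $\partial_\epsilon v$. This system can be solved modulo any power of $\epsilon$, with initial value $W$.

A formal solution of \eqref{heat} is determined by its initial value. So $W^\epsilon$ lies on $\cL$ modulo every power of $\epsilon$, and the identity $W^\epsilon=J^{\tw}([W^\epsilon]_{\geq0}-z)$ holds over $A[\epsilon]$. Now set $\epsilon=1$ and $x=\lambda$.
\end{proof}

Rational functions of $x$ will be regarded as elements of $K[[x-\lambda]]$ by Taylor expansion.

\section{The logarithmic Givental space}\label{space}

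\subsection{Step functions}

A point of $\RR^m$ is \emph{generic} if it lies on no rational hyperplane through the origin. A \emph{step function} assigns to each generic point $\xi$ an element $G_\xi$ of some vector space, and is constant on the chambers of a finite arrangement of such hyperplanes. All our step functions vanish outside the positive orthant. A piecewise polynomial is a step function whose values are polynomials. For series, the term is applied to each coefficient.

There is a unique way to attach a rational function $S(c)$ to each full-dimensional pointed rational cone $c\subset\RR^m$ so that $S$ is additive under subdivision and
\[
S(\{h_1,\dots,h_m\geq0\})=\frac{|\det(h_1,\dots,h_m)|}{h_1\cdots h_m}
\]
for independent linear forms $h_k$ \cite{Brion}. For a step function with values in rational functions, put
\[
B(G)=\sum_cG_c\,S(c),
\]
the sum being over chambers. If $G$ is a continuous piecewise polynomial on a smooth cone $c$, then $B(G)/S(c)$ is a polynomial, and it is the pushforward of $G$ in equivariant Chow rings \cite[Theorem 2.3]{Brion}. We call this \emph{Brion's formula}.

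Fix $w\in\ZZ^r$, a step function $G$ on $\RR^r$ and a generic point $\xi\in\sigma$. The ray $\xi-\RR_{>0}w$ crosses finitely many hyperplanes of the arrangement, one at a time. Write each of them as $a=0$, with $a$ linear and $a(w)=1$. Let $\Delta_aG$ be the value of $G$ just after the crossing minus the value just before. The symbol $\sum_a$ denotes the sum over these crossings, including the one where the ray leaves $\sigma$, if there is one. It is empty if $w=0$. The sequence of chambers met by the ray depends only on the chamber of $\xi$ and the signs of the numbers $a(\xi)-a'(\xi)$. Such sums therefore define step functions of $\xi\in\sigma$, which we extend by zero.

\subsection{The projection}

Let $\cH_w$ and $\cH^+_w$ be the summands of $\cH$ and $\cH^+$ indexed by $w$. They are graded by giving $x_i$, $z$ and divisor classes degree one. Since $\pp_w\cdot\pp_{w'}\subset\pp_{w+w'}$, the space $\cH$ is a ring. For $F\in\cH_w$ we have $F|_\xi=F_\xi(\delta+wz,z)$. This substitution identifies $H[x][z^{\pm1}]$ with $H[\lambda][z^{\pm1}]$ and $H[x][z]$ with $H[\lambda][z]$, so $F$ is determined by the $F|_\xi$. Truncations and residues are always taken after substituting.

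\begin{definition}
Let $\alpha$ be a step function with values in $z^{-1}(H\otimes K)[z^{-1}]\,y^w$. Its \emph{wall term} is
\[
\omega(\alpha)_\xi=\sum_a(\Delta_a\alpha)\big|_{z=-a(\delta)}.
\]
We extend $\omega$ linearly to sums over $w$.
\end{definition}

This makes sense because $a(\delta)$ is invertible in $H\otimes K$. The wall term does not depend on $z$.

\begin{proposition}\label{polarisation}
Let $F\in\cH_w$ and $\alpha_\xi=[F|_\xi]_{<0}$. There is a unique $F^+\in\cH^+_w$ such that
\[
F|_\xi=F^+|_\xi+\alpha_\xi+\omega(\alpha)_\xi
\]
for all generic $\xi\in\sigma$. The map $F\mapsto F^+$ is $H$-linear, preserves degrees and is the identity on $\cH^+_w$.
\end{proposition}

\begin{proof}
A ray can leave $\sigma$ only through a facet $x_i=0$ with $w_i>0$, and $F$ vanishes there. So at every crossing $\Delta_aF=(a(\delta)+z)G_a$ with $G_a\in H[\lambda][z^{\pm1}]$. Taking polar parts gives
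\[
\Delta_a\alpha=(a(\delta)+z)[G_a]_{<0}-\Res_{z=0}G_a.
\]
Hence $\omega(\alpha)_\xi=-\sum_a\Res_{z=0}G_a$, and the only candidate for $F^+$ is
\begin{equation}\label{projection}
F^+|_\xi=[F|_\xi]_{\geq0}+\sum_a\Res_{z=0}\frac{\Delta_aF}{a(\delta)+z}.
\end{equation}
This is polynomial on each chamber. We must show that its jump across a hyperplane is divisible by the equation of the hyperplane, both in the interior of $\sigma$ and at the facets with $w_i>0$.

Suppose first that the hyperplane is $a=0$ with $a(w)=1$; this includes those facets. Comparing two points of one ray, just before and just after the crossing, shows that $\alpha+\omega(\alpha)$ jumps by $(a(\delta)+z)[G_a]_{<0}$. So $F^+$ jumps by $(a(\delta)+z)[G_a]_{\geq0}$, as required.

Suppose next that the hyperplane is $h=0$ with $h(w)=0$. Let $\xi^0\in\sigma$ be generic within the hyperplane, and let $\xi^\pm$ be nearby generic points on either side. The ray from $\xi^0$ meets $a=0$ and $a'=0$ at the same moment exactly when $a\equiv a'$ modulo $h$. Group the crossings of the rays from $\xi^\pm$ accordingly. Modulo $h$, the sum of $\Delta_aF/a$ over one group telescopes to the jump of $F|_{h=0}$ along the ray from $\xi^0$, divided by $a$. By continuity of $F$ this is the same for $\xi^+$ and $\xi^-$. Now $h(\delta+wz)=h(\delta)$ does not involve $z$, so reduction modulo $h$ commutes with truncations and residues. The two values of \eqref{projection} therefore agree modulo $h$.

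The last sentence of the proposition is clear from \eqref{projection}.
\end{proof}

\begin{example}\label{lowdegree}
An element of negative degree projects to zero. Suppose that $w$ has a positive coordinate. Then an element of $\cH_w$ of degree zero also projects to zero, since $\pp_w$ contains no non-zero constant. An element $F$ of degree one projects to a piecewise linear function, whose derivative at $\xi$ in the direction $w$ is the coefficient of $z$ in $F|_\xi$. If this coefficient is a constant $b$, then $F^+=b\min_{w_i>0}(x_i/w_i)\,y^w$.
\end{example}

\subsection{The pairing}

For $F\in\cH_w$ and $G\in\cH_{-w}$ put
\begin{equation}\label{pairing}
\Omega(F,G)=\Res_{z=0}\int_X\delta_1\cdots\delta_r\ B\big(F(x,z)G(x,-z)\big)\Big|_{x=\delta+wz},
\end{equation}
and let all other pairs of summands be orthogonal. By Brion's formula $B(FG)$ has at most simple poles, and only along the facets of $\sigma$. There is no pole along $x_i=0$ when $w_i\neq0$, because $FG$ vanishes on that facet. The other poles are cancelled by the factors $\delta_i$. So $\Omega$ takes values in $\QQ[\lambda]$.

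We can also write
\begin{equation}\label{pairing2}
\Omega(F,G)=\sum_c\Res_{z=0}\Big(S(c)(\delta+wz)\,G_c(\delta+wz,-z),\ F|_c\Big),
\end{equation}
expanding $S(c)(\delta+wz)$ as a power series in $z$. In this form $F|_c$ may be replaced by any step function with values in $(H\otimes K)((z))\,y^w$. If $G\in\cH^+$, the result depends only on the polar part of that step function.

\section{Logarithmic invariants}\label{invariants}

Fix $\beta$ and $u_0,\dots,u_n\in\ZZ^r$ with sum $d(\beta)$, and let $M=\overline{M}_{0,n+1}(X,\beta)$. Let $\frM$ be the stack of prestable genus zero curves with markings $0,\dots,n$ and a degree $d_v\in\ZZ^r$ on each component, the total being $d(\beta)$. It is smooth with normal crossings boundary. We replace it by a finite open union of strata containing the image of $M$.

\subsection{The tropical factor}

Let $\Gamma$ be the dual tree of a point of $\frM$. Write $v(j)$ for the vertex carrying marking $j$, and take $v(0)$ as the root. For an edge $e$, let $\Gamma_e$ be the rooted subtree beyond $e$, and put
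\[
w_e=\sum_{v\in\Gamma_e}d_v-\sum_{j\,:\,v(j)\in\Gamma_e}u_j.
\]
These are the slopes forced by the balancing condition. If the root has position $x\in\RR^r$ and the edges have lengths $\ell_e$, then the vertex $v$ has position $p_v=x-\sum w_e\ell_e$, summed along the path from the root to $v$. Let
\[
\sigma_\Gamma=\{(x,\ell):\ell_e\geq0\text{ for all }e,\ p_v\in\sigma\text{ for all }v\}.
\]
Given piecewise polynomials $g_0,\dots,g_n$ on $\sigma$, put $g=\prod_jg_j(p_{v(j)})$ and
\[
P_\Gamma=\Big(\prod_e\ell_e\Big)B\big(1_{\sigma_\Gamma}\,g\big)\in\QQ(x,\ell).
\]

For a step function $G$ on $\RR^r$, with values in rational functions of $x$ and possibly other variables, define
\begin{equation}\label{cauchy}
(\sC_wG)_\xi(x,\ell)=\frac{G_\xi(x-w\ell)}{\ell}+\sum_a\frac{(\Delta_aG)(x-w\ell)}{\ell-a(x)}\qquad(\xi\in\sigma).
\end{equation}
Define a step function $A_\Gamma$ for each rooted tree recursively, by
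\begin{equation}\label{tree}
A_\Gamma=1_\sigma\prod_{j\geq1\text{ at the root}}g_j\ \prod_{e\text{ at the root}}(\sC_{w_e}A_{\Gamma_e})(x,\ell_e).
\end{equation}

\begin{lemma}\label{fubini}
We have $P_\Gamma=(\prod_e\ell_e)B(g_0A_\Gamma)$. For each generic $\xi$, the function $P_{\Gamma,\xi}=(\prod_e\ell_e)A_{\Gamma,\xi}$ expands as a power series in $\ell$ over $\QQ(x)$, and setting $\ell_e=0$ in it gives $P_{\Gamma/e,\xi}$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a step function on $\RR^r$ with values in $\QQ$, and let $\xi\in\sigma$ be generic. As functions of $\ell$,
\[
1_{\ell\geq0}\,\varphi(\xi-w\ell)=\varphi(\xi)1_{\ell\geq0}+\sum_a(\Delta_a\varphi)1_{\ell\geq a(\xi)}
\]
away from finitely many points. If $c$ is a cone in the space of the other variables and $b$ is a linear form there, then the cone $\{\ell\geq b\}$ over $c$ has $S=S(c)/(\ell-b)$. Now $B$ is linear over the field of rational functions. So its value is unchanged if we remove $\ell_e$ from the domain and replace a factor $1_{\ell_e\geq0}\,G(p_v-w_e\ell_e)$ by $(\sC_{w_e}G)(p_v,\ell_e)$, provided that the chambers of the other factors do not involve $\ell_e$. Doing this for each edge, starting with those furthest from the root, proves the first claim.

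Each $\ell_e$ occurs at most once in the denominator of $A_{\Gamma,\xi}$. The other factors of the denominator are linear forms which are non-zero at $\ell=0$. This gives the expansion. The last claim holds because $\ell\,\sC_wG$ restricts to $G$ at $\ell=0$, and because setting $\ell_e=0$ commutes with the operators attached to the other edges.
\end{proof}

Thus $P=(P_\Gamma)_\Gamma$ and $P_\xi=(P_{\Gamma,\xi})_\Gamma$ are strict piecewise power series on the cone stack of $\frM$, with coefficients in $\QQ(x)$. They define classes on $\frM$ \cite{MPS}, and hence classes $[P],[P_\xi]\in H^*(M)\otimes\QQ(x)$. By the lemma,
\begin{equation}\label{chambers}
[P]=\sum_cS(c)\,g_{0,c}\,[P_c].
\end{equation}

\begin{definition}\label{correlator}
For $t_j=g_j\gamma_j(-z)^{k_j}y^{-u_j}\in\cH^+$ put
\[
\langle t_0,\dots,t_n\rangle_\beta=\int_{[M]^{\vir}}e_\lambda\cdot[P]\Big|_{x=\lambda+\ev_0^*D+u_0\psi_0}\cdot\prod_{j=0}^n\ev_j^*\gamma_j\,\psi_j^{k_j}\ \in K.
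\]
The correlator is zero if $\sum_ju_j\neq d(\beta)$, and it is extended multilinearly.
\end{definition}

\subsection{The virtual class}

Suppose that every $u_j$ lies in $\NN^r$. Let $\frV$ be the stack of maps to $\argmr$ lying over $\frM$. Its objects are curves with $r$ line bundles, again denoted $L_i$, and a section of each. Let $\frV^{\log}$ be the corresponding stack of logarithmic maps with contact orders $u_j$. It is logarithmically smooth, with cones $\sigma_\Gamma$.

The morphism $\rho\colon M\to\frV$ has a perfect obstruction theory dual to $R\pi_*f^*T^{\log}_X$. The space of stable logarithmic maps is $M\times_{\frV}\frV^{\log}$, and its virtual class is $\rho^![\frV^{\log}]$ \cite{AW}. The \emph{logarithmic invariant} with insertions $t_0,\dots,t_n$ is the integral of $g\prod_j\ev_j^*\gamma_j\,\psi_j^{k_j}$ against $\rho^!$ of the fundamental class of any subdivision of $\frV^{\log}$ on whose cones $g$ is polynomial.

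\begin{proposition}\label{geometric}
Suppose that the $D_i$ are nef and that every $u_j$ lies in $\NN^r$. Then $\langle t_0,\dots,t_n\rangle_\beta$ is a polynomial in $\lambda$, and its value at $\lambda=0$ is the logarithmic invariant.
\end{proposition}

\begin{proof}
We may shrink $\frM$ so that every $d_v$ lies in $\NN^r$. In genus zero the stack of curves with $r$ line bundles is $\frM\times B\GG_m^r$, and $R^1\pi_*L_i=0$ on it. So $\frV$ is the total space of the vector bundle $\bigoplus_i\pi_*L_i$. It is unobstructed over $\frM$, and $\rho^![\frV]=[M]^{\vir}$ by functoriality of virtual pullback \cite{Man}. Its Chow ring is $A^*(\frM)[x]$, where $x_i$ is the sum of $u_{0,i}\psi_0$ and the first Chern class of $L_i$ at marking $0$. Since $\rho^!$ commutes with proper pushforward, it suffices to compute the pushforward $\Theta(x)\in A^*(\frM)[x]$ of $g$ to $\frV$.

The function $b_i=\max_v(x-p_v)_i$ depends only on $\ell$. Choose a smooth projective subdivision $\frM'\to\frM$ on whose cones every $b_i$ is linear. Let $\frN$ be the induced subdivision of $\frV^{\log}$, and put $\frV'=\frV\times_{\frM}\frM'$.

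A logarithmic map from a curve $C/S$ to $\argmr$ is a section $p$ of $\overline{M}_C^{\,r}$. On a tree its slopes are determined by the degrees and the contact orders. So $p$ is determined by its value $x$ at the root, which is subject only to the conditions $p_v\geq0$. Over $\frM'$ these say that $\mu_i=x_i-b_i$ is a section of $\overline{M}_S$. Therefore
\[
\frN=\frM'\times\argmr,
\]
with coordinates $\mu_i$ on the second factor. Put $N_i=\cO(\mu_i)$, so that
\[
L_i=\cO(p_i-\mu_i)\otimes\pi^*N_i.
\]
Restricting to marking $0$ gives $c_1(N_i)=x_i-b_i$, so the two meanings of $x_i$ agree. The function $p_i-\mu_i$ is non-negative, is defined on the universal curve of $\frM'$, and vanishes at some vertex of every fibre. The canonical section of $\cO(p_i-\mu_i)$ is thus non-zero on every fibre, and it makes $N_i$ a subbundle of $\pi_*L_i$. The morphism $\frN\to\frV'$ is the inclusion of the total space of $\bigoplus_iN_i$.

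We now push $g$ forward in three steps. Brion's formula applies to subdivisions of cone stacks, since it can be checked on each cone \cite[Proposition 76]{PRSS}. Let $\kappa$ be a maximal cone of the subdivision of $\RR_{\geq0}^{E(\Gamma)}$, and let $\tilde\kappa\subset\sigma_\Gamma$ be its preimage. Then $S(\tilde\kappa)=S(\kappa)/\prod_i\mu_i$. So the pushforward of $g$ to $\frN$ is the strict piecewise polynomial $g'$ given on $\tilde\kappa$ by
\[
g'=\frac{\prod_i\mu_i}{S(\kappa)}\,B(1_{\tilde\kappa}\,g).
\]
This is a polynomial in $x$ with coefficients in $A^*(\frM')$. Its pushforward to $\frV'$ is
\begin{equation}\label{upstairs}
g'\prod_ie(\pi_*L_i/N_i)=\frac{g'}{\prod_i\mu_i}\prod_ie(\pi_*L_i),
\end{equation}
where on the right we extend scalars to $\QQ(x)$ and expand $1/\mu_i$ in powers of $b_i$. The Euler classes on the right are pulled back from $\frV$. By Brion's formula, the pushforward of $g'/\prod_i\mu_i$ to $\frM$ is given on the cone of $\Gamma$ by
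\[
\Big(\prod_e\ell_e\Big)\sum_\kappa B(1_{\tilde\kappa}\,g)=P_\Gamma.
\]
Hence $\Theta(x)=[P]\prod_ie(\pi_*L_i)$. Replacing $x$ by $x+\lambda$ has the effect of replacing $L_i$ by $L_i\otimes\lambda_i$. The first two factors in Definition \ref{correlator} therefore multiply to $\Theta(x+\lambda)$, which proves both claims.
\end{proof}

\section{The mirror theorem}\label{proof}

\subsection{The logarithmic $J$-function}

For $t_1,\dots,t_n$ as in Definition \ref{correlator}, put $u_0=d(\beta)-\sum_{j\geq1}u_j$ and
\[
Z_{\xi,\beta}(t_1,\dots,t_n)=y^{u_0}\sum_\nu\phi^\nu\int_{[M]^{\vir}}e_\lambda\,[P_\xi]\,\frac{\ev_0^*\phi_\nu}{z-\psi_0}\prod_{j=1}^n\ev_j^*\gamma_j\,\psi_j^{k_j}.
\]
Here $x$ is left as a free variable. Now fix $t\in\frm\cH^+$ and set
\[
Z_\xi=\sum_{\beta,n}\frac{Q^\beta}{n!}Z_{\xi,\beta}(t,\dots,t)=\sum_wZ_{w,\xi}(x,z)\,y^w,\qquad\alpha_\xi=[\widehat Z_\xi]_{<0},
\]
with the hat as in Lemma \ref{shift}. Both $Z$ and $\alpha$ are step functions of positive order.

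\begin{lemma}\label{generating}
For $G\in\cH^+$ we have $\Omega(\alpha,G)=\sum_{\beta,n}\frac{Q^\beta}{n!}\langle G,t,\dots,t\rangle_\beta$.
\end{lemma}

\begin{proof}
We may replace $\alpha$ by $\widehat Z$ in \eqref{pairing2}. For any power series $F(z)$ with coefficients in $H\otimes K$,
\[
\Res_{z=0}\sum_\nu\big(F(z),\phi^\nu\big)\frac{\ev_0^*\phi_\nu}{z-\psi_0}=(\ev_0^*F)(\psi_0).
\]
So the residue turns the substitution $x=\delta+u_0z$ into $x=\lambda+\ev_0^*D+u_0\psi_0$. The claim now follows from \eqref{chambers}.
\end{proof}

\begin{definition}
The \emph{logarithmic $J$-function} at $t$ is the step function
\[
J^{\log}(t)|_\xi=z+t|_\xi+\alpha_\xi+\omega(\alpha)_\xi\qquad(\xi\in\sigma).
\]
\end{definition}

\begin{theorem}\label{recursion}
Let $D$ be any simple normal crossings divisor. Then $J^{\log}(t)|_\xi\in\cL$ for every generic $\xi\in\sigma$. Equivalently,
\begin{equation}\label{fixedpoint}
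\alpha_\xi=\big[J^{\tw}\big(t|_\xi+\omega(\alpha)_\xi\big)\big]_{<0}.
\end{equation}
Moreover $\alpha$ is the only step function of positive order satisfying \eqref{fixedpoint}.
\end{theorem}

\begin{proof}
Uniqueness holds because the right-hand side of \eqref{fixedpoint} is contracting in $\alpha$. To prove the equation we first construct a point of $\cL$ depending on $x$, and then apply Lemma \ref{shift}.

\emph{Step 1: a sum over trees.} Let $R=(R_\Gamma)_\Gamma$ be a strict piecewise power series on $\frM$. Let $R^\circ_\Gamma$ be obtained by keeping the monomials of $R_\Gamma$ which involve every $\ell_e$, and dividing by $\prod_e\ell_e$. Sorting monomials by their support gives the standard formula
\[
[R]=\sum_\Gamma\frac{1}{|\Aut\Gamma|}\,\iota_{\Gamma*}\Big(R_\Gamma^\circ\big|_{\ell_e=-\psi_e-\psi'_e}\Big),
\]
where $\iota_\Gamma$ is the gluing map and $\psi_e,\psi_e'$ belong to the two branches at the node $e$; compare \cite[Section 6.2]{HMPPS}.

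Take $R=P_\xi$. Discarding the monomials which do not involve $\ell_e$ replaces the operator $\ell_e\sC_{w_e}$ by $\ell_e\sC_{w_e}-\mathrm{id}$. So $P^\circ_{\Gamma,\xi}$ is computed by the recursion \eqref{tree}, with $\sC_w$ replaced by
\begin{equation}\label{reduced}
(\sC^\circ_wG)_\xi(x,\ell)=\frac{G_\xi(x-w\ell)-G_\xi(x)}{\ell}+\sum_a\frac{(\Delta_aG)(x-w\ell)}{\ell-a(x)}.
\end{equation}
This is a power series in $\ell$.

\emph{Step 2: cutting at the root.} By the splitting axiom for twisted invariants, $Z_\xi$ is now a sum over rooted trees, with a twisted invariant at each vertex and $\sum_\nu\phi_\nu\otimes\phi^\nu$ on each edge. Consider the insertions at the root. A marking $j\geq1$ contributes $t_\xi(x,-\psi)$. The sum over all subtrees attached along an edge of slope $w$ is the sum which defines $Z_w$, except that $\sC_w^\circ$ is applied with $\ell=-\psi-\psi'$ and the factor $1/(z-\psi')$ is absent. Taking a residue substitutes $\psi'$ for the variable of that factor. So an edge contributes $E_\xi(x,-\psi)$, where
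\[
E_\xi(x,z)=\sum_wy^w\Res_{z'=0}\big(\sC_w^\circ Z_w(\,\cdot\,,z')\big)_\xi(x,z-z').
\]
This is a power series in $z$ of positive order. The automorphism factors give a root with $n$ such markings and $k$ edges the weight $1/(n!\,k!)$. Therefore
\[
z+t_\xi+E_\xi+Z_\xi=J^{\tw}(t_\xi+E_\xi).
\]
By Lemma \ref{shift},
\begin{equation}\label{oncone}
z+t|_\xi+\widehat E_\xi+\widehat Z_\xi\in\cL.
\end{equation}

\emph{Step 3: the edge term.} Fix $w$. Under $x=\delta+wz$ and $\ell=z-z'$ we have
\[
x-w\ell=\delta+wz',\qquad\ell-a(x)=-a(\delta)-z'.
\]
These are substitutions in formal power series in $z$ and $z'$, and $Z_w(x,z')$ is a polynomial in $1/z'$ at each order. So they commute with the residue.

Write $Z_{w,\xi}(\delta+w\zeta,z')=\sum_{j\geq0,\,k\geq1}c_{jk}\zeta^jz'^{-k}$. The first term of \eqref{reduced} contributes
\[
\sum_{j,k}c_{jk}\Res_{z'=0}z'^{-k}\,\frac{z'^j-z^j}{z-z'}=-\sum_{j\geq k}c_{jk}z^{j-k}=-[\widehat Z_{w,\xi}]_{\geq0}
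\]
to the coefficient of $y^w$ in $\widehat E_\xi$. The second term contributes
\[
-\sum_a\Res_{z'=0}\frac{\Delta_a\widehat Z_w(z')}{a(\delta)+z'}=\sum_a\big[\Delta_a\widehat Z_w\big]_{<0}\Big|_{z=-a(\delta)},
\]
since $-\Res_{z'=0}z'^{-k}/(b+z')=(-b)^{-k}$ for $k\geq1$. Hence $\widehat E_\xi+\widehat Z_\xi=\alpha_\xi+\omega(\alpha)_\xi$, and \eqref{oncone} is the assertion of the theorem.
\end{proof}

\subsection{The $I$-function}

\begin{proof}[Proof of Theorems \ref{mirror} and \ref{cone}]
Let $F\in z+\frm\cH$ satisfy $F|_\xi\in\cL$ for every generic $\xi\in\sigma$, and put $t=F^+-z$. By Proposition \ref{polarisation} the polar part of $F$ satisfies \eqref{fixedpoint}. By uniqueness, $F=J^{\log}(t)$. This is one direction of Theorem \ref{cone}.

We check that $I(s)$ is such an element. As $\cH$ is a ring, $(J_\beta+z\partial_cJ_\beta)(s_0,z)$ has coefficients in $\cH$. Consider the coefficient of $y^w$ in the term of \eqref{Ifunction} indexed by $\beta$, and suppose that $w_i>0$. If $w_i>D_i\cdot\beta$, this coefficient is a multiple of an element of $\cH_{w-d(\beta)}$, which vanishes on $x_i=0$. If $w_i\leq D_i\cdot\beta$, the operator $\sM_\beta$ supplies the factor $x_i$. So $I(s)\in z+\frm\cH$.

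Next, $I(s)|_\xi=\widehat W$ for
\[
W=(I^{\tw}+z\partial_{c_\xi(x,z)}I^{\tw})(s_{0,\xi}(x)).
\]
It lies on $\cL$ by \eqref{lefschetz} and Lemma \ref{shift}. Hence $I(s)=J^{\log}(\tau(s))$, and Lemma \ref{generating} gives the formula of Theorem \ref{mirror}.

The term of $I(s)$ with $\beta=0$ is $z(1+c)e^{s_0/z}$, which is $z+s$ plus terms at least quadratic in $s$. So $s\mapsto\tau(s)-s$ is contracting, and $\tau$ is a bijection. In particular every $J^{\log}(t)$ lies in $z+\frm\cH$. The other direction of Theorem \ref{cone} is Theorem \ref{recursion}.
\end{proof}

\section{Examples}\label{examples}

In this section the $D_i$ are nef. If $s$ is independent of $z$ and is a multiple of $1\in H$, the string equation gives
\begin{equation}\label{scalar}
I(s)=\sum_\beta\sM_\beta\big(Q^\beta y^{d(\beta)}e^{s/z}J_\beta(0,z)\big).
\end{equation}
The class $J_\beta(0,z)$ has degree $1+K_X\cdot\beta$. For $\beta\neq0$ it involves only negative powers of $z$, and it vanishes unless $\beta$ is a sum of classes of rational curves.

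\subsection{Log Fano pairs}

\begin{proof}[Proof of Theorem \ref{fano}]
Take $s=\sum_{j=1}^n\epsilon_jy^{-u_j}$. A term of \eqref{scalar} with curve class $\beta'$ and $m$ factors $\epsilon_j$ has degree $1-m+(K_X+D)\cdot\beta'$. Apart from $z+s$, this is negative unless $m=0$ and $(K_X+D)\cdot\beta'=-1$. In that case the term has degree zero. If $d(\beta')\neq0$ it projects to zero by Example \ref{lowdegree}. If $d(\beta')=0$ it is $J_{\beta'}(0,z)\in\cH_0$, which also projects to zero. So $\tau(s)=s$.

Now apply Theorem \ref{mirror} with $G=\gamma(-z)^ky^{-u_0}$, and take the coefficient of $Q^\beta\epsilon_1\cdots\epsilon_n$. As $B(1_\sigma)=1/(x_1\cdots x_r)$, the correlator is
\[
\Res_{z=0}\,z^{k-n}\int_X\gamma\,J_\beta(0,z)\prod_{i=1}^r\frac{\prod_{m=0}^{D_i\cdot\beta}(\delta_i+mz)}{\delta_i+u_{0,i}z}.
\]
Cancel the denominators, set $\lambda=0$ and use Proposition \ref{geometric}.
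\end{proof}

\subsection{Log Calabi--Yau pairs}

Suppose that $K_X+D$ has degree zero on every rational curve. Let $\Pi=\sum_\beta\Pi_\beta Q^\beta$, where $\Pi_\beta$ is $\prod_i(D_i\cdot\beta)!$ times the coefficient of $1\in H$ in $J_\beta(0,1)$. This is the quantum period of $X$, regularised with respect to $D$.

\begin{proposition}\label{cy}
There are unique piecewise linear functions $s_\beta\in\pp_{d(\beta)}$, with $s_\beta=0$ when $d(\beta)=0$, such that at every generic point of $\sigma$
\begin{equation}\label{transport}
[Q^\beta]\ \Pi\,\exp\Big(\sum_{\beta'}Q^{\beta'}\partial_{d(\beta)}s_{\beta'}\Big)=0\qquad(\beta\neq0).
\end{equation}
For $u\in\NN^r$ define $\theta_u=\sum_{d(\beta)\leq u}c_\beta Q^\beta y^{d(\beta)-u}$ by $c_0=1$ and
\begin{equation}\label{theta}
[Q^\beta]\ \Big(\sum_{\beta'}c_{\beta'}Q^{\beta'}\Big)\,\Pi\,\exp\Big(-\sum_{\beta'}Q^{\beta'}s_{\beta'}\big(u-d(\beta)\big)\Big)=0\qquad(\beta\neq0,\ d(\beta)\leq u).
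\end{equation}
Put $s=\sum_\beta Q^\beta y^{d(\beta)}s_\beta$. Then for $u_1,\dots,u_n\in\NN^r$ and $G\in\cH^+$,
\[
\sum_\beta Q^\beta\langle G,y^{-u_1},\dots,y^{-u_n}\rangle_\beta=\Omega\Big(\sum_\beta\sM_\beta\Big(Q^\beta y^{d(\beta)}\frac{\theta_{u_1}\cdots\theta_{u_n}}{z^n}\,e^{s/z}J_\beta(0,z)\Big),\,G\Big).
\]
\end{proposition}

\begin{proof}
Solve $\tau(s')=\sum_j\epsilon_jy^{-u_j}$. If $\epsilon_j$ has degree one and $Q^\beta$ has degree zero, then the iteration which produces $s'$ keeps it homogeneous of degree one. So $s'=s+\sum_j\epsilon_j\theta_j$, with $s$ of degree one and $\theta_j$ of degree zero. The coefficients of $Q^\beta$ in $s$ and $\theta_j$ lie in $\cH^+_{d(\beta)}$ and $\cH^+_{d(\beta)-u_j}$.

The equations for the classes with $d(\beta)=0$ involve no other classes, and $s=0$ solves them. The other coefficients of $s$ are piecewise linear functions $s_\beta$. The coefficients of $\theta_j$ are constants, which vanish unless $d(\beta)\leq u_j$. So \eqref{scalar} applies to $s'$, and Theorem \ref{mirror} gives the last formula. It remains to identify $s$ and $\theta_j$.

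The left-hand side of \eqref{transport} is the coefficient of $zQ^\beta$ in $I(s)|_\xi$. It vanishes because $I(s)^+=z$. The equation expresses $\partial_{d(\beta)}s_\beta$ in terms of lower order coefficients. As $s_\beta$ vanishes where the ray $\xi-\RR_{>0}d(\beta)$ leaves $\sigma$, this determines $s_\beta$.

Finally let $w=d(\beta)-u_j\leq0$. The projection of a degree zero element of $\cH_w$ is a constant, so it can be computed at any $\xi$. Choose $\xi$ whose ray crosses no wall. There the projection is the coefficient of $z^0$, and the closure of the chamber of $\xi$ contains $-w$, so $\partial_ws_{\beta'}=-s_{\beta'}(-w)$. The vanishing of the coefficient of $\epsilon_jQ^\beta$ in $\tau(s')$ is therefore \eqref{theta}.
\end{proof}

\begin{example}
Let $X=\PP^2$, let $D_1$ be a line and $D_2$ a conic. Let $N_d$ be the invariant of degree $d$ with one marking, of contact order $(d,2d)$. Here $\Pi=\sum_d\binom{2d}{d}Q^d$. Put $Q=q/(1+q)^2$ and $b=-2\log(1+q)$. Then $\Pi\,dQ/Q=dq/q$, and so $[Q^d]\,\Pi e^{d\cdot b}F=[q^d]\,F$ for every power series $F$. It follows that \eqref{transport} is solved by
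\[
\sum_dQ^ds_d=b\,m,\qquad m=\min(x_1,x_2/2).
\]
At $\lambda=0$ the class $\delta_1\delta_2$ is twice the class of a point, and $B(m^k)=\frac12(1-k)x_1^{k-2}$ on the line $x_2=2x_1$. Hence
\[
N_d=\frac1{d^2}[Q^d]\,\Pi e^{d\cdot b}(1-d\cdot b)=\frac{2(-1)^{d-1}}{d^2}.
\]
This agrees with the multiple cover contributions \cite{GPS} of the two lines tangent to the conic at $D_1\cap D_2$.
\end{example}

\section{Divisors which are not nef}\label{nonnef}

Let a torus $T$ act on $X$ preserving each $D_i$, and linearise $L_i$ so that its canonical section is invariant. Definition \ref{correlator} makes sense in completed equivariant cohomology, where it gives power series over $K$ in the equivariant parameters $\chi$ of $T$. Their coefficients are correlators, in fibre classes, of the smooth projective varieties $X\times^T(\CC^{N+1}\setminus0)^{\dim T}$. So Theorem \ref{recursion} and Lemma \ref{generating} compute them from the equivariant twisted invariants of $X$. What we need is a replacement for Proposition \ref{geometric}.

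\begin{proposition}\label{equivariant}
Suppose that every $u_j$ lies in $\NN^r$, and that $H^1(C,f^*L_i)$ has no part of weight zero at any $T$-fixed point of $M$. Then the equivariant correlator is the expansion of a rational function of $(\lambda,\chi)$. This function is regular at $\lambda=0$ for generic $\chi$, and its value there is the equivariant logarithmic invariant.
\end{proposition}

\begin{proof}
We keep the notation of the proof of Proposition \ref{geometric}, but allow negative degrees. The descriptions of $\frN$ and $g'$ are unchanged. Give $M$ and $\frV$ their derived structures as mapping stacks, so that $\frV'$ is the total space of the complex $\bigoplus_iR\pi_*L_i$. Put
\[
M'=M\times_{\frM}\frM',\qquad Y=M'\times_{\frV'}\frN.
\]
Both are proper and quasi-smooth, and $[Y]^{\vir}=\rho^![\frN]$. So the logarithmic invariant is the integral of $g'\Psi$ over $[Y]^{\vir}$, where $\Psi=\prod_j\ev_j^*\gamma_j\,\psi_j^{k_j}$.

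Since $\frN$ is the total space of $\bigoplus_iN_i$, the stack $Y$ is the derived zero locus in $M'$ of an invariant section of
\[
\cQ=\bigoplus_i\mathrm{cone}\big(N_i\to R\pi_*f^*L_i\big).
\]
The map from $N_i$ is injective on every fibre, so $\cQ$ is perfect of amplitude $[0,1]$. By hypothesis its fixed part $\cQ^{\mathrm{fix}}$ on the fixed locus $M'^T$ is a vector bundle. Taking derived fixed loci commutes with fibre products. Thus $Y^T$ is the derived zero locus of a section of $\cQ^{\mathrm{fix}}$, and its virtual normal bundle is $N^{\vir}-\cQ^{\mathrm{mov}}$, where $N^{\vir}$ is that of $M'^T$. By virtual localisation \cite{GP,AKLPR}, the logarithmic invariant is
\[
\int_{[M'^T]^{\vir}}\frac{g'\,\Psi\,e(\cQ^{\mathrm{fix}})\,e(\cQ^{\mathrm{mov}})}{e(N^{\vir})}.
\]
Replace $L_i$ by $L_i\otimes\lambda_i$ in $g'$ and $\cQ$. The result is a rational function, regular at $\lambda=0$ for generic $\chi$, with the above value there. By localisation on $M'$, its expansion in $\chi$ is the integral over $[M']^{\vir}$ of $\Psi e_\lambda\,g'/\prod_i\mu_i$, with $x$ replaced by $x+\lambda$. The calculation following \eqref{upstairs} shows that this is the correlator.
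\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $f\colon C\to X$ be a genus zero stable map, and let $C'$ be the union of the components mapped into $D_i$. On every other component the section of $f^*L_i$ is non-zero and vanishes where that component meets $C'$. So the kernel of $f^*L_i\to f^*L_i|_{C'}$ has non-negative degree on each component of its support, and
\[
H^1(C,f^*L_i)=H^1(C',f^*L_i).
\]
Suppose that $f$ is $T$-fixed, and that some one-parameter subgroup fixes $f(C')$ pointwise and acts on the fibres of $L_i$ over it with non-zero weight. By stability this subgroup acts trivially on $C'$. Then $H^1(C,f^*L_i)$ has no part of weight zero. For a toric pair the subgroup given by the ray of $D_i$ has this property, so Proposition \ref{equivariant} applies.

In general, let $\widetilde X$ be the fibre product over $X$ of the $r$ varieties $\mathrm{Bl}_{D_i\times\{0,\infty\}}(X\times\PP^1)$. This is a blow-up of $X\times(\PP^1)^r$ on which $T=\GG_m^r$ acts. Let $\widetilde D_i$ be the strict transform of $D_i\times(\PP^1)^r$. As the $D_i$ meet transversely, $\widetilde X$ is smooth and $\widetilde D$ has simple normal crossings. Over the open torus in $(\PP^1)^r$ the pair is $(X,D)\times T$.

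Regard $\beta$ as a class in a general fibre. Every stable map of this class lies in a fibre. So the invariants of $(X,D)$ are those of $(\widetilde X,\widetilde D)$ with the class of a general fibre inserted at marking $0$. A $T$-fixed map lies over a fixed point of $(\PP^1)^r$. Over such a point the $i$th factor of $T$ fixes $\widetilde D_i$ pointwise and acts on its normal bundle with weight $\pm1$. Proposition \ref{equivariant} applies again.

In both cases the invariants are obtained by setting first $\lambda=0$ and then $\chi=0$.
\end{proof}

\section{Comparison with Tseng--You theory}\label{comparison}

Suppose that the $D_i$ are nef, and take $s=t+\sum_j\epsilon_jy^{-u_j}$ with $t\in\frm H$ and $u_j\in\NN^r$. Then $I(s)$ is polynomial in $x$. Divide the coefficient of $y^w$ by $\prod_{w_i>0}x_i$ and substitute $x=D+wz$. The result is the limit, for large rooting parameters, of the extended $I$-function of \cite{TY}. The orbifold mirror map is the truncation of this quotient to non-negative powers of $z$.

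The logarithmic mirror map is different. For $r=2$, the term $x_1x_2z^{-1}y^{(1,1)}$ contributes nothing to the orbifold mirror map, but by Example \ref{lowdegree} it projects to $\min(x_1,x_2)\,y^{(1,1)}$. We finish by showing how this accounts for the basic discrepancy between the two theories.

\begin{example}
We return to the geometry of \cite[Section 1.2]{NR} and \cite[Example 3.3]{Shafi}. Let $X=\PP^2$ with hyperplane class $h$, and let $D$ be the union of two lines. Consider conics through two points, with two further markings of contact orders $(2,0)$ and $(0,2)$, and insert $\psi$ at the marking of contact order $(2,0)$.

Put $\eta=\eta_1+\eta_2$ and work modulo $\eta_1^2,\eta_2^2,\epsilon^2$ and $Q^3$. In the $J$-function of $\PP^2$ at $\eta h^2$, the coefficients of $Q$, $Q\eta_j$, $Q\eta_1\eta_2$ and $Q^2\eta_1\eta_2$ are
\[
\frac{z}{(h+z)^3},\qquad\frac1{h+z},\qquad\frac hz,\qquad\frac1{z(h+z)^2}.
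\]
Let $m=\min(x_1,x_2)$. Using Example \ref{lowdegree}, the solution of $\tau(s)=\epsilon y^{(0,-2)}+\eta h^2$ is
\[
s=\epsilon y^{(0,-2)}+\eta h^2-m\Big(Qy^{(1,1)}(\eta+\eta_1\eta_2h)+Q^2y^{(2,2)}\eta_1\eta_2\Big).
\]
The coefficient of $\epsilon\eta_1\eta_2Q^2y^{(2,0)}$ in $I(s)$ is
\[
\frac{\prod_{i=1}^2(\delta_i+z)(\delta_i+2z)}{z^2(h+z)^2}+\frac{m^2}{z^2}+m\cdot(\text{a polynomial in }x).
\]
Since $B(m)=0$ and $B(m^2)=-1$, the invariant is
\[
\Res_{z=0}\int_{\PP^2}\Big(\frac{h(h+2z)}{z}-\frac{h^2}{z}\Big)=1-1=0.
\]
The first term is the value given by the Tseng--You series, and the second comes from the piecewise linear mirror map.

The answer can be seen directly. The maps have the form $\zeta\mapsto[a\zeta^2:b:q(\zeta)]$ with $q$ quadratic, and the point conditions allow only two values for the cross-ratio of the four markings. In each of the resulting pencils, the component carrying the two tangency markings has four special points of constant cross-ratio. So $\psi$ has degree zero.
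\end{example}

\end{document}
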